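\documentclass{llncs}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{paralist}
\usepackage[T1]{fontenc}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\opt}{\mathrm{OPT}}

\let\doendproof\endproof
\renewcommand{\endproof}{\qed\doendproof}

\title{A Constant-Factor Approximation for Coloring Circle Graphs\\
and for Fixed-Order Book Embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\pagestyle{plain}
\maketitle

\begin{abstract}
We consider the problem of distributing the edges of a graph with a prescribed vertex order over the fewest pages of a book or, equivalently, of coloring a circle graph with the fewest colors. We prove that every circle graph can be colored in deterministic polynomial time with $20\chi_f+O(\chi_f^{3/4})$ colors, where $\chi_f$ is its fractional chromatic number. This gives a constant-factor approximation, whereas the best previous ratio was logarithmic in the optimum. The main tool is a rounding theorem for chain partitions of partial orders whose error does not depend on the number of elements.
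\end{abstract}

\section{Introduction}

Many layout tasks require connecting prescribed points on the boundary of a region by curves. If crossings cannot be avoided, the curves are distributed over crossing-free layers, and one wants few layers. The question arises in circuit design~\cite{clr}, in sorting with parallel stacks~\cite{ei}, and in hybrid graph drawings. In the \emph{intersection-link representations} of Angelini et al.~\cite{ilr}, a dense subgraph is shown as an arrangement of overlapping objects, and the other edges are curves attached to the arrangements. For cliques of rectangles, those authors test in linear time whether one layer suffices when the geometry is given, and they connect the model with book embeddings. They also ask about dense graphs other than cliques. In that setting curves may join two points of the same arrangement, whose boundary then acts as the spine of a book.

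This paper is about the optimization problem common to these settings. Let $H$ be a graph with a linear order $\prec$ of its vertices. Two edges $(a,b)$ and $(c,d)$ \emph{cross} if $a\prec c\prec b\prec d$. The {\sc Fixed-Order Book Embedding} problem asks for a partition of the edges of $H$ into the minimum number of crossing-free sets, called \emph{pages}. The crossing graphs that arise are exactly the \emph{circle graphs}, the intersection graphs of chords of a circle. The problem is thus to color a circle graph with $\chi$ colors, where $\chi$ is its chromatic number.

The problem goes back to Even and Itai~\cite{ei} in 1971. Garey, Johnson, Miller, and Papadimitriou~\cite{gjmp} proved it $\mathcal{NP}$-hard. Unger~\cite{unger} showed hardness for four colors, which excludes approximation ratios below $5/4$ unless $\mathcal P=\mathcal{NP}$. For three colors, quasi-polynomial algorithms were found recently~\cite{egls,bdprz}; see~\cite{brs} for the history of this case.

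The known approximation guarantees come from comparing $\chi$ with the clique number $\omega$. Gy\'arf\'as~\cite{gyarfas} bounded $\chi$ by a function of $\omega$, \v{C}ern\'y~\cite{cerny} used $O(\omega\log n)$ colors for $n$ vertices, Davies and McCarty~\cite{dm} used $O(\omega^2)$, and Davies~\cite{davies} used $O(\omega\log\omega)$. The resulting ratio $O(\log\chi)$ is, to our knowledge, the best one known. This comparison cannot give more, since Kostochka~\cite{kostochka} constructed circle graphs with $\chi=\Omega(\omega\log\omega)$. In particular, the bound $\chi\le2\omega$ claimed in~\cite{unger} does not hold.

We show that the logarithm disappears if the clique number is replaced by the fractional chromatic number $\chi_f$.

\begin{theorem}\label{th:main}
There is a deterministic polynomial-time algorithm that properly colors any circle graph $G$ with at most $20\chi_f(G)+O(\chi_f(G)^{3/4})$ colors.
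\end{theorem}

Since $\chi_f\le\chi$, this is a constant-factor approximation on all instances. The proof and its consequences are organized as follows.

\begin{compactitem}
\item In Section~\ref{se:rounding} we round a fractional chain partition of an arbitrary partial order, while nearly preserving the number of chains that meet each of many given convex sets. We follow the scheme of Arora, Frieze, and Kaplan~\cite{afk}, who merge matchings in pairs by cutting alternating cycles. Their error grows with the number of elements. We avoid this by making all cuts on a few chains and repairing them along these chains, using a short cycle decomposition as in~\cite{chu}.
\item In Section~\ref{se:partition} we color the chords that run between the parts of a given partition of the spine into $m$ intervals, with an additive loss that depends polylogarithmically on $m$. The intervals are merged in an order guided by the fractional coloring, in the spirit of Guillemot and Marx~\cite{gm}.
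\item In Section~\ref{se:general} we show that it is enough to apply this result recursively with $m$ polynomial in $\chi_f$, which proves Theorem~\ref{th:main}. The recursion and its counting argument adapt the pillar method of Davies and McCarty~\cite{dm} and Davies~\cite{davies}.
\item In Section~\ref{se:drawings} we apply the theorem to book embeddings and to intersection-link representations with given geometry.
\end{compactitem}

Section~\ref{se:conclusions} lists the questions that remain.

\section{Chord Model}\label{se:preliminaries}

A \emph{chord diagram} is a set $E$ of $n$ \emph{chords} $e=(l(e),r(e))$, with $l(e)<r(e)$, such that each \emph{position} $1,\dots,2n$ is an endpoint of exactly one chord. For two chords with $l(e)<l(f)$ we say that:
\begin{itemize}
\item $e$ and $f$ \emph{cross} if $l(f)<r(e)<r(f)$; and
\item $e$ \emph{encloses} $f$ if $r(f)<r(e)$.
\end{itemize}
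The circle graph $G$ has vertex set $E$, and crossing chords are adjacent. A diagram can be computed from $G$ in polynomial time~\cite{gptc}. Logarithms are binary, and all hidden constants are absolute.

A \emph{fractional coloring} gives a weight $\mu(S)\geq0$ to each independent set $S$ so that $\sum_{S\ni e}\mu(S)=1$ for every chord $e$. The minimum total weight is $\chi_f$, and $\omega\le\chi_f\le\chi$. The separation problem of the dual linear program asks for an independent set of maximum weight, which dynamic programming finds in polynomial time in circle graphs~\cite{gavril}. Hence an optimal fractional coloring with polynomial support can be computed in polynomial time~\cite{gls}. We fix such a coloring $\mu$ and set
\[
k=\max\{2,\lceil\chi_f\rceil\}.
\]
For $F\subseteq E$, let $x(F)$ be the total weight of the independent sets that intersect $F$. The function $x$ is subadditive, and $x(F)\ge1$ if $F\ne\emptyset$.

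An \emph{interval} is a nonempty set of consecutive positions. A set of chords \emph{meets} an interval if one of its chords has an endpoint there. For disjoint intervals $A$ and $B$, let $E(A,B)$ be the set of chords with one endpoint in each. We call $A$ and $B$ \emph{neighbors} if $E(A,B)\neq\emptyset$. If two chords of $E(A,B)$ do not cross, then one encloses the other. Thus, enclosure is a partial order on $E(A,B)$ whose chains are the independent subsets of $E(A,B)$.

We start with two consequences of the sparsity of outerplanar graphs.

\begin{lemma}\label{le:density}
For any $m\ge2$ pairwise disjoint intervals, the sum of $x(E(A,B))$ over all unordered pairs $\{A,B\}$ of them is at most $(2m-3)k$. In particular, at most $(2m-3)k$ pairs are neighbors.
\end{lemma}

\begin{proof}
Fix an independent set $S$ and join $A$ to $B$ whenever $S$ intersects $E(A,B)$. No two of these edges cross in the left-to-right order of the intervals, so they form a simple outerplanar graph, with at most $2m-3$ edges. Multiply by $\mu(S)$ and sum over $S$.
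\end{proof}

\begin{lemma}\label{le:degree}
A partition of an interval into $m_0\ge2$ intervals can be refined in polynomial time into at most $2m_0$ intervals, each of which has fewer than $16k$ neighbors in the refined partition.
\end{lemma}

\begin{proof}
While some interval $A$ has at least $16k$ neighbors, split it after its shortest prefix that is a neighbor of $8k$ of them. Each position contributes at most one neighbor, so both parts have at least $8k$ neighbors. Splitting other intervals does not decrease these numbers. If the process ends with $m$ intervals, at least $m-m_0$ of them result from a split. By Lemma~\ref{le:density} we get $8k(m-m_0)\le4km$, that is, $m\le2m_0$.
\end{proof}

We also use Hoeffding's inequality~\cite{hoeffding} with a union bound, in the standard constructive form given by the method of conditional expectations~\cite{raghavan}.

\begin{lemma}[\cite{hoeffding,raghavan}]\label{le:hoeffding}
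Let $X_1,\dots,X_t$ be independent random vectors in $\mathbb Z^D$ with explicitly given finite distributions. Suppose that coordinate $j$ of $X_i$ lies in a range of length $c_{ij}$, and that $\sum_ic_{ij}^2\le W$ for every $j$. One can find in deterministic polynomial time an outcome in which every coordinate of $\sum_iX_i$ exceeds its expectation by at most $O(\sqrt{W\log(2D)})$.
\end{lemma}

\section{Rounding Fractional Chain Partitions}\label{se:rounding}

In this section $P$ is an arbitrary finite partially ordered set. A subset $Q$ is \emph{convex} if $p<q<r$ and $p,r\in Q$ imply $q\in Q$. For a partition $\cC$ of $P$ into chains, $z_\cC(Q)$ denotes the number of chains that intersect $Q$. A \emph{fractional chain partition} $\lambda$ gives nonnegative weights to nonempty chains so that the chains containing any one element have total weight $1$. We write $z_\lambda(Q)$ for the total weight of the chains that intersect $Q$. Our goal is the following.

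\begin{theorem}\label{th:rounding}
Let $\lambda$ be a fractional chain partition of $P$ of total weight at most an integer $k\ge2$, and let $\cQ$ be a family of convex sets with $P\in\cQ$. One can compute in polynomial time a chain partition $\cC$ such that
\[
z_\cC(Q)\le z_\lambda(Q)+O\big(k^{2/3}\log^3(2k|\cQ|)\big)\qquad\text{for every }Q\in\cQ.
\]
\end{theorem}

The core of the proof is the case in which $\lambda$ is the average of two chain partitions.

\begin{lemma}\label{le:merge}
Let $\cA$ and $\cB$ be chain partitions of $P$ with at most $\kappa$ chains in total, let $\cQ$ be a nonempty family of convex sets, and let $L=\log(2\kappa|\cQ|)$. One can compute in polynomial time a chain partition $\cC$ such that
\[
z_\cC(Q)\le\tfrac12\big(z_\cA(Q)+z_\cB(Q)\big)+O(\kappa^{2/3}L^2)\qquad\text{for every }Q\in\cQ.
\]
\end{lemma}

\begin{proof}
Define a directed multigraph on $P\cup\{o\}$, where $o$ is a new vertex. Each chain $p_1<\dots<p_t$ of $\cA$ or $\cB$ contributes its own directed cycle $o,p_1,\dots,p_t,o$, which we identify with the chain. An arc \emph{enters} $Q$ if its head is in $Q$ and its tail is not.

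Every directed cycle of this graph consists of $o$ and a chain of $P$. By convexity, it enters $Q\in\cQ$ exactly once if the chain intersects $Q$, and never otherwise. It therefore suffices to construct a nonnegative integer circulation that passes through every element of $P$ and whose flow into each $Q\in\cQ$ obeys the stated bound. Decomposing it into cycles and deleting repeated elements then gives $\cC$. We proceed in five steps.

\smallskip
(Step A: Trails.) Every $p\in P$ has two incoming and two outgoing arcs. Couple the two incoming arcs, and couple the two outgoing arcs. The couplings arrange the arcs into \emph{trails}, each of which is cyclic or has both ends at $o$. When a trail is traversed, its arcs are passed alternately forward and backward.

\smallskip
(Step B: Cuts.) Let $s=\lceil\kappa^{1/3}\rceil$. Traverse each trail once, starting from an end if it has one. Close a \emph{block} as soon as the arcs passed since the previous block include $s$ arcs that enter a common set of $\cQ$, and call these $s$ arcs the \emph{witnesses} of the block. Each block, and the remainder of each trail, has at most $s$ arcs entering any one set of $\cQ$. At most $\kappa$ arcs enter each set, so there are at most $\kappa|\cQ|$ blocks.

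The witnesses of a block lie on $s$ distinct chains. Hence, for any collection of blocks, some chain contains a witness of at least an $s/\kappa$ fraction of them. Choosing such chains greedily, we obtain $O(\kappa L/s)=O(\kappa^{2/3}L)$ chains, called \emph{buses}, that together contain a witness of every block.

In each block choose a witness on a bus, and let $p\in P$ be its head. Break the coupling of the two incoming arcs of $p$, call $p$ a \emph{cut}, and assign it to that bus. A vertex chosen twice is assigned only once. The trails fall into \emph{pieces}. There is a cut in every block or at its boundary, so each piece is contained in the union of two blocks and one remainder. It thus has at most $3s$ arcs entering any one set of $\cQ$. A piece is \emph{open} if its trail has been cut. There are at most $2\kappa|\cQ|$ open pieces, and each has two ends, which lie at cuts or at $o$.

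We will give each piece a direction and \emph{keep} the arcs that it passes forward. Exactly one arc of each unbroken coupling is then kept. In particular, every $p\in P$ has one kept outgoing arc, and it has one kept incoming arc unless it is a cut. The \emph{excess} of a cut is its number of kept incoming arcs minus one. Give an end of an open piece the sign $+1$ if the piece is directed towards it, and $-1$ otherwise. The excess of a cut is half the sum of the signs of the two ends at that cut.

\smallskip
(Step C: Units.) For each bus, list the ends at the cuts assigned to it, in their order along the bus. Put the ends of open pieces at $o$ in one further list. Let $g=O(\kappa^{2/3}L)$ be the number of lists. We gather the pieces into \emph{units}, in rounds.

Suppose that $N>8g$ open pieces are not yet in a unit. In each list, divide the ends of these pieces into consecutive groups of eight, where the last group may be smaller. This gives $\nu\le N/4+g<3N/8$ groups. View the $N$ pieces as the edges of a multigraph on the groups. As long as $2\nu$ edges remain, deleting vertices of degree at most two leaves a subgraph of minimum degree at least three. Breadth-first search in this subgraph finds a cycle of length $O(\log(2\nu))=O(L)$, possibly a loop or two parallel edges. Remove the edges of this cycle and make them a unit. The round ends when fewer than $2\nu<3N/4$ edges remain.

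After $O(L)$ rounds at most $8g$ open pieces are left. Each of these, and each uncut trail, becomes a unit by itself. Every unit has two opposite \emph{orientations}: the two directions of its only piece, or the two ways of directing its pieces consistently around its cycle.

Orient the units arbitrarily. In each group of a round, the signs contributed by the cycles of that round sum to zero. A prefix of a list splits at most one group per round. So the signs in the prefix have a sum of absolute value at most $O(L)$ plus the number of ends of leftover pieces in the list. There are at most $16g$ such ends overall. We conclude that each bus $R$ has an integer $\beta_R$, independent of the orientations, that bounds in absolute value every prefix sum of the excesses of the cuts assigned to $R$, and that
\[
\sum_R\beta_R=O(gL)=O(\kappa^{2/3}L^2).
\]

\smallskip
(Step D: Orientations.) Orient the units independently and uniformly at random. Each arc is kept with probability $1/2$, so the expected number of kept arcs entering $Q$ is $\frac12(z_\cA(Q)+z_\cB(Q))$. One unit has $O(sL)$ arcs entering $Q$, and all units together have at most $\kappa$. Lemma~\ref{le:hoeffding}, with $W=O(\kappa sL)$, gives orientations for which all these expectations are exceeded by at most $O(L\sqrt{\kappa s})=O(\kappa^{2/3}L)$.

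\smallskip
(Step E: Repair.) Send one unit of flow along each kept arc. In addition, send flow along each bus $R$, starting with $\beta_R$ units on the arc that leaves $o$ and adding the excess of each cut assigned to $R$ when passing it. This additional flow is an integer between $0$ and $2\beta_R$ on every arc of $R$. Flow is now conserved at every element of $P$, and hence also at $o$. It passes through every element, since each has a kept outgoing arc. Finally, a bus enters a set $Q\in\cQ$ at most once, so the buses add at most $2\sum_R\beta_R=O(\kappa^{2/3}L^2)$ to the flow into $Q$.
\end{proof}

\begin{proof}[of Theorem~\ref{th:rounding}]
Let $L=\log(2k|\cQ|)$. Consider the digraph on $P\cup\{o\}$ with an arc $(p,q)$ whenever $p<q$, and with arcs $(o,p)$ and $(p,o)$ for all $p\in P$. Take the nonnegative circulations that carry exactly one unit through each $p\in P$ and at most $k$ units through $o$. By flow integrality they form an integral polytope, whose integer points are the chain partitions with at most $k$ chains. The weights $\lambda$ define a point of this polytope, in which the flow into a convex set $Q$ is $z_\lambda(Q)$. Write this point, in polynomial time~\cite{gls}, as a convex combination of integer points. We obtain a random chain partition $\cA$ with at most $k$ chains such that $z_\cA(Q)$ has expectation $z_\lambda(Q)$ for all $Q\in\cQ$.

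Apply Lemma~\ref{le:hoeffding} to $t=2^{\lceil\log k\rceil}$ independent copies of $\cA$, with $W=tk^2$. This gives partitions $\cA_1,\dots,\cA_t$ with
\[
\frac1t\sum_i z_{\cA_i}(Q)\le z_\lambda(Q)+O(\sqrt{kL})\qquad\text{for every }Q\in\cQ.
\]
Let $\Delta=O(k^{2/3}L^2)$ be the error term of Lemma~\ref{le:merge} for $\kappa=4k$. If $\Delta\log t>k$, then $\cA_1$ already satisfies the theorem, as it has at most $k$ chains. Otherwise, merge the partitions in pairs by Lemma~\ref{le:merge}, in $\log t$ rounds, until one is left. Since $P\in\cQ$, after $i$ rounds each partition has at most $k+i\Delta\le2k$ chains, so $\kappa=4k$ is valid throughout. Each round raises the average count for each $Q$ by at most $\Delta$. The total error is $O(\sqrt{kL})+\Delta\log t=O(k^{2/3}L^3)$.
\end{proof}

\section{Coloring with a Given Partition of the Spine}\label{se:partition}

In this section we return to the chord diagram. Let $\cP$ be a partition of an interval $J$ into $m\ge2$ intervals. The \emph{cells} of $\cP$ are the nonempty sets $E(A,B)$ with distinct $A,B\in\cP$. We color their union $E(\cP)$.

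A \emph{hierarchy} for $\cP$ is a binary tree of intervals whose root is $J$, whose leaves are the members of $\cP$, and in which each internal node is the disjoint union of its two children. For an internal node $V$ with children $V_1$ and $V_2$, let $E_V=E(V_1,V_2)$. These sets partition $E(\cP)$. For a node $A\subseteq V$, let $E_V[A]$ be the set of chords of $E_V$ with an endpoint in $A$. In particular, $E_V[V]=E_V$.

\begin{lemma}\label{le:hierarchy}
One can compute in polynomial time a hierarchy of height $O(\log m)$ in which every internal node $A$ satisfies $\sum_{V\supseteq A}x(E_V[A])\le9k$, where the sum runs over $A$ and its ancestors.
\end{lemma}

\begin{proof}
We merge intervals in rounds, starting from $\cP$. Suppose that the current partition has $m'\ge2$ members, and let $d(A)$ be the sum of $x(E(A,B))$ over its members $B\neq A$. Form $\lfloor m'/2\rfloor$ disjoint pairs of consecutive members. By Lemma~\ref{le:density}, the values of $d$ sum to at most $(4m'-6)k\le8k\lfloor m'/2\rfloor$. Hence at least one ninth of the pairs $A_1,A_2$ satisfy $d(A_1)+d(A_2)\le9k$. Merge each such pair into a new node. The number of members drops by at least $m'/27$, so there are $O(\log m)$ rounds.

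Let $A=A_1\cup A_2$ be created in this round. We have $E_A[A]=E(A_1,A_2)$. For a proper ancestor $V$ we have $E_V[A]=E(A,B_V)$, where $B_V$ is the child of $V$ not containing $A$. The intervals $B_V$ are pairwise disjoint. Each is a union of members of the current partition, because $V$ is created in a later round. By subadditivity, the sum in the statement is at most $d(A_1)+d(A_2)$.
\end{proof}

The recursion in Section~\ref{se:general} needs the coloring to have a normal form inside each cell. A \emph{step} of a chain is a pair $(p,q)$ of consecutive chords of the chain, with $p$ enclosing $q$. A partition of a cell into chains is \emph{combed} if it has no two steps $(p,q)$ and $(p',q')$ with
\begin{equation}\label{eq:comb}
l(p')<l(q)<l(q')\qquad\text{and}\qquad r(q)<r(p')<r(p).
\end{equation}
This is the non-crossing property of the lines in Hammersley's process~\cite{ad}. We can now prove the main result of the section.

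\begin{theorem}\label{th:partition}
There is a constant $c$ such that, for every integer $K\ge9k+c\,k^{2/3}\log^4(km)$, one can compute in polynomial time:
\begin{itemize}
\item a proper coloring of $E(\cP)$ with at most $K$ colors; and
\item for each cell, a combed partition into at most $K$ monochromatic chains, called \emph{bundles}.
\end{itemize}
\end{theorem}

\begin{proof}
Take the hierarchy of Lemma~\ref{le:hierarchy} and an internal node $V$. Restricting the independent sets of $\mu$ to $E_V$ gives a fractional chain partition of $E_V$ of total weight at most $k$. Each set $E_V[A]$ is convex, since both endpoints vary monotonically along a chain. Apply Theorem~\ref{th:rounding} to these fewer than $2m$ sets. We obtain a chain partition $\cC_V$ of $E_V$ in which at most $x(E_V[A])+O(k^{2/3}\log^3(km))$ chains meet each node $A\subseteq V$. The hierarchy has height $O(\log m)$, so for a suitable $c$ every internal node $A$ satisfies
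\begin{equation}\label{eq:load}
\sum_{V\supseteq A}z_{\cC_V}(E_V[A])\le K.
\end{equation}

Next we comb the cells. Each cell is a convex subset of some $E_V$, so each chain of $\cC_V$ intersects it in consecutive chords. Suppose that two steps $(p,q)$ and $(p',q')$ inside the cell satisfy~\eqref{eq:comb}. Then $p'$ encloses $q$. Also, $p$ encloses $q'$, since $l(p)<l(q)<l(q')$ and $r(q')<r(p')<r(p)$. Replacing the two steps by $(p',q)$ and $(p,q')$ therefore gives another chain partition of $E_V$. The sum of $r(a)\,l(b)$ over all steps $(a,b)$ increases by $(r(p)-r(p'))(l(q')-l(q))\ge1$. This sum is $O(n^3)$, so after polynomially many exchanges all cells are combed.

The exchanges preserve~\eqref{eq:load}. Indeed, the number of chains intersecting a convex set equals its size minus the number of steps inside it, and each cell is contained in or disjoint from each set $E_V[A]$. The bundles of a cell are its nonempty intersections with the chains of $\cC_V$. There are at most $K$ of them, by~\eqref{eq:load} with $A=V$.

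Finally, visit the internal nodes from the root downwards. At a node $A$, give the chains of $\cC_A$ distinct colors, avoiding the colors of those chains of proper ancestors that meet $A$. By~\eqref{eq:load}, $K$ colors suffice. To see that the coloring is proper, let $e\in E_A$ cross $f\in E_V$. The nodes $A$ and $V$ are not disjoint, so we may assume $A\subseteq V$. If $A=V$, then $e$ and $f$ lie in different chains of $\cC_A$. Otherwise, $f$ has an endpoint between the endpoints of $e$, so its chain meets $A$. In both cases the colors differ.
\end{proof}

\section{Coloring Arbitrary Circle Graphs}\label{se:general}

Applied to the partition into single positions, Theorem~\ref{th:partition} gives a constant ratio when $k\ge\log^{12}n$. In this section we remove the dependence on $n$.

The algorithm is recursive and starts with the interval of all positions. To \emph{process} an interval $J$ with at least two positions, it chooses a partition $\cP_J$ of $J$, colors $E(\cP_J)$ by Theorem~\ref{th:partition}, and then processes the members of $\cP_J$. When $J$ is about to be processed, the following hold.

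\begin{itemize}
\item (Property 1) The chords with both endpoints in $J$ are uncolored.
\item (Property 2) Each chord with exactly one endpoint in $J$ is colored. It lies in a bundle of a cell $E(A,B)$, where $A\supseteq J$ and $B$ are siblings in the recursion tree. We call $B$ the \emph{far side} of the cell. The far sides of different such cells are disjoint from each other and from $J$.
\end{itemize}

We will choose $\cP_J$ so that few of the existing bundles meet each member. To bound the size of $\cP_J$, we show that many interleaved bundles force a large clique. The outermost and the innermost chord of a bundle are called \emph{extreme}.

\begin{lemma}\label{le:order}
Let $E(A,B)$ be a cell with a combed partition into bundles. Let $I$ be a subinterval of $A$ or of $B$ that contains no endpoint of an extreme chord of these bundles. The bundles that meet $I$ can be linearly ordered so that the following holds. If bundles $C_1<\dots<C_t$ have endpoints $s_1<\dots<s_t$ in $I$, respectively, then the cell contains $t$ pairwise crossing chords, each with an endpoint in $[s_1,s_t]$.
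\end{lemma}

\begin{proof}
Two chords of the cell cross if and only if $l$ and $r$ order them in the same way. This criterion is symmetric in $l$ and $r$. So is the combing condition: after exchanging $l$ with $r$ and reversing all chains, condition~\eqref{eq:comb} for the steps $(q',p')$ and $(q,p)$ is the original condition for $(p,q)$ and $(p',q')$. Hence we may assume that $I$ lies on the side of the left endpoints.

Let $C$ be a bundle that meets $I$. Its outermost chord starts before $I$, and its innermost chord starts after $I$. Thus, for each $s\in I$ there is a unique step $(p,q)$ of $C$ with $l(p)\le s<l(q)$. Write $C(s)=p$, and order the bundles by increasing $r(C(s))$.

This order does not depend on $s$. Namely, when we pass from $s-1$ to $s$, only a bundle with a step $(p,q)$ such that $l(q)=s$ changes its value, from $r(p)$ to $r(q)$. The current step $(p',q')$ of any other bundle satisfies $l(p')<l(q)<l(q')$. As the partition is combed, $r(p')$ does not lie between $r(q)$ and $r(p)$.

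Now let $e_t=C_t(s_t)$ and, for $i=t-1,\dots,1$, let $e_i=C_i(l(e_{i+1}))$. By downward induction, $s_i\le l(e_i)<l(e_{i+1})\le s_t$. Comparing $C_i$ and $C_{i+1}$ at the position $l(e_{i+1})$ gives $r(e_i)<r(e_{i+1})$. Hence $e_1,\dots,e_t$ pairwise cross.
\end{proof}

\begin{lemma}\label{le:split}
Suppose that at most $T$ bundles meet $J$ when it is about to be processed, where $T\ge1$. Then $J$ can be partitioned in polynomial time into at least two and at most $5T^2$ intervals, each met by at most $2k$ of these bundles.
\end{lemma}

\begin{proof}
At most $2T$ positions of $J$ are endpoints of extreme chords. Make each of them an interval by itself. The rest of $J$ consists of at most $2T+1$ intervals. Let $I$ be one of them.

We order all the bundles that meet $I$. Bundles of the same cell are ordered by Lemma~\ref{le:order}. Bundles of different cells are ordered by their far sides, in the cyclic order of the positions that starts just after $J$. Observe that two chords from different cells cross whenever their endpoints in $I$ come in the same order as their far sides.

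We claim that, if bundles $C_1<\dots<C_t$ have endpoints $s_1<\dots<s_t$ in $I$, then $t\le k$. Divide the sequence into maximal runs from the same cell. For each run, Lemma~\ref{le:order} gives a clique of the size of the run, with its endpoints in $I$ between the first and the last position of the run. By the observation, the union of these cliques is a clique. Hence $t\le\omega\le k$.

Scan $I$ from left to right, and close an interval as soon as $2k$ bundles meet it. Let $I_1,\dots,I_b$ be the closed intervals; at most one further interval remains. Consider the $2kb$ pairs $(i,j)$ such that the $j$-th bundle meets $I_i$. By the claim, at most $k$ pairs have the same difference $j-i$, and this difference takes at most $b+T-1$ values. Thus $2kb\le k(b+T-1)$, which gives $b\le T-1$. So $I$ is divided into at most $T$ intervals.

In total there are at most $2T+(2T+1)T\le5T^2$ intervals. If there is only one, split it arbitrarily into two.
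\end{proof}

\begin{proof}[of Theorem~\ref{th:main}]
For a constant $\gamma\ge2$, set
\[
K=\lceil9k+\gamma k^{3/4}\rceil,\qquad T=2k+16kK,\qquad M=10T^2.
\]
We have $\log(kM)=O(\log\gamma+\log k)$, and so $c\,k^{2/3}\log^4(kM)=O(k^{3/4}\log^4\gamma)$, where $c$ is the constant of Theorem~\ref{th:partition}. Fix $\gamma$ so large that this is at most $\gamma k^{3/4}$ for all $k\ge2$. Then Theorem~\ref{th:partition} applies, with this $K$, to every partition into at most $M$ intervals.

We use a palette of $2K+2k$ colors and maintain the following invariant: \emph{when an interval $J$ is about to be processed, at most $T$ bundles meet it, and they have at most $K+2k$ colors.} Initially there are no bundles.

To process $J$, take the partition of Lemma~\ref{le:split} and refine it by Lemma~\ref{le:degree}. The result $\cP_J$ has at most $M$ members. Each is met by at most $2k$ of the existing bundles and has fewer than $16k$ neighbors in $\cP_J$. By the invariant, some $K$ colors of the palette do not occur on bundles that meet $J$. Color $E(\cP_J)$ with these colors by Theorem~\ref{th:partition}. A previously colored chord that crosses a chord of $E(\cP_J)$ has an endpoint in $J$, so the coloring remains proper.

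Consider a member $A$ of $\cP_J$. It is met by at most $2k$ old bundles. The new bundles that meet it come from fewer than $16k$ cells, with at most $K$ bundles each, and they have at most $K$ colors in total. Processing the other members colors no chord with an endpoint in $A$. Hence the invariant holds for $A$.

Every processed interval is split into at least two parts, so fewer than $2n$ intervals are processed, each in polynomial time. The recursion ends with single positions, and then every chord is colored. The number of colors is at most $2K+2k=20k+O(k^{3/4})$, and $k\le\chi_f+1$.
\end{proof}

\section{Book Embeddings and Intersection-Link Representations}\label{se:drawings}

In this section we state the consequences for drawings. Given an ordered graph, replace each vertex by consecutive positions, one for each incident edge, arranged so that edges with a common endvertex do not cross. The pages are then the independent sets of the resulting diagram, and Theorem~\ref{th:main} gives the following.

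\begin{corollary}\label{co:book}
Given a graph with a vertex order, one can compute in polynomial time a book embedding with this order and at most $20\,\opt+O(\opt^{3/4})$ pages, where $\opt$ is the minimum for this order.
\end{corollary}

Now consider an intersection-link representation with given geometry. The input consists of $h$ arrangements, whose outer boundaries enclose pairwise disjoint closed topological disks, and of link-edges with prescribed distinct endpoints on these boundaries. The objects and the graphs that they represent are arbitrary, and a link-edge may have both ends on the same disk. A \emph{layer} is a set of link-edges that can be drawn outside the disks without crossings.

\begin{corollary}\label{co:links}
The link-edges can be partitioned in polynomial time into at most $(20+2h)\,\opt+O(\opt^{3/4})$ layers, where $\opt$ is the minimum number of layers.
\end{corollary}

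\begin{proof}
The link-edges with both ends on one disk form a chord diagram. Those in a common layer are independent, and every independent set can be drawn in a thin collar of the disk. By Theorem~\ref{th:main}, $20\,\opt+O(\opt^{3/4})$ layers suffice for these link-edges, on all disks at once.

Next, fix two disks. Number the endpoints clockwise on the first and counterclockwise on the second. For link-edges between the two disks, write $e<f$ if both numbers of $e$ are smaller than those of $f$. The link-edges of a layer have the same cyclic order in both numberings, so they form at most two chains. A minimum chain partition, which can be found by bipartite matching, thus has at most $2\,\opt$ chains. Each chain can be drawn in a thin neighborhood of the two disks and of one curve joining them. Finally, the pairs of disks can be partitioned into at most $h$ matchings, and the pairs of a matching can be joined by disjoint curves. Hence $2h\,\opt$ further layers suffice.
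\end{proof}

\section{Conclusions and Open Problems}\label{se:conclusions}

The chromatic number of a circle graph is within a constant factor of its fractional chromatic number, and a coloring of this quality can be found in polynomial time. This determines the approximability of {\sc Fixed-Order Book Embedding} up to the value of the constant. Three questions remain.

\begin{enumerate}
\item What is the best constant? We did not optimize the factor $20$, and the constant hidden in the lower-order term is large. How large can $\chi/\chi_f$ be for circle graphs as $\chi_f$ grows?
\item Can the error in Theorem~\ref{th:rounding} be reduced to $\sqrt k$ times a polylogarithmic factor?
\item Can the ratio in Corollary~\ref{co:links} be made independent of the number of arrangements? This would give a common approximation algorithm for graph thickness and for fixed-order book embedding.
\end{enumerate}

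\end{document}
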